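\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Gad}{\mathbf{G}^{\mathrm{ad}}}
\newcommand{\Str}{\mathbf{Str}}
\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\kb}{\overline{k}}
\newcommand{\head}[1]{\vskip2mm\noindent{\bf #1}}

\begin{document}
\title{\bf Albert algebras and the rationality problem for trialitarian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
{\it We prove that every simple algebraic group of trialitarian type $D_4$ with trivial Tits algebras, simply connected or adjoint, is stably rational over its field of definition. In type ${}^3D_4$ these groups are rational. The field and its characteristic are arbitrary. The simply connected groups in question are the automorphism groups of twisted compositions of rank $8$. It follows that they are $R$-trivial and satisfy weak approximation.}
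\end{abstract}

\section{Introduction}
This paper settles the stable rationality problem for trialitarian groups with trivial Tits algebras, over any field.

Let $\bG$ be a connected semisimple group over a field $k$. The variety of $\bG$ is unirational over $k$. The \emph{rationality problem} asks when it is rational, or at least stably rational (see \cite{CP}, \cite{V}). A stably rational group is $R$-trivial. For isotropic, simply connected simple groups, $R$-triviality amounts to a positive answer to the Kneser-Tits problem over all extensions of $k$ (\cite{G3}, Thm. 7.2). Some hypothesis on $\bG$ is needed, since there are non-rational adjoint groups (\cite{M}) and non-rational spinor groups (\cite{CM}) of type $D_n$.

A group of type ${}^3D_4$ or ${}^6D_4$ determines a separable cubic extension $L/k$, which is cyclic in the first case and non-cyclic in the second. It also determines a central simple $L$-algebra of degree $8$, its Allen algebra. The Tits algebras of the group are trivial exactly when the Allen algebra is split. The simply connected groups with this property are the groups $\Aut(A/L)$ of automorphisms of an Albert algebra $A\supset L$ that fix $L$ pointwise. Every separable cubic subfield of an Albert division algebra gives an anisotropic example.

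We prove that these groups, and their adjoint forms, become rational after multiplication by an affine space of dimension $51$. When $L/k$ is cyclic, we prove that they are themselves rational.

Prasad solved the Kneser-Tits problem for isotropic trialitarian groups (\cite{Pr}). The closest work on the anisotropic groups $\Aut(A/L)$ is that of Thakur (\cite{Th1}, \cite{Th3}) and of Alsaody, Chernousov and Pianzola (\cite{ACP1}, \cite{ACP2}). They prove $R$-triviality for the structure group of $A$, and for $\Aut(A)$ when $A$ is a first Tits construction. Their results join an element of $\Aut(A/L)(k)$ to the identity by a rational curve in a group of type $E_6$ or $F_4$, but the curve need not lie in $\Aut(A/L)$. As far as we know, even the $R$-triviality of $\Aut(A/L)$ was open.

The proof has two parts. For $L$ cyclic, we use an idea of Thakur (\cite{Th1}, \S3): extend a generator of the Galois group of $L$ to an automorphism of an isotope of $A$, multiply by this extension, and consider the fixed subalgebra of the product. We show that this construction fibres the group over a stably rational variety, with groups of type $A_2$ as fibres.

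For $L$ non-cyclic there is no such automorphism. We show instead that the stable birational class of $\Aut(A/L)$ depends neither on $L$ nor on the choice of $A$ in its isotopy class. For this we use torsors over the affine line, as Gille does in his proof of the norm principle (\cite{G1}). Thakur's cyclicity theorem (\cite{Th2}) then brings us back to the cyclic case.

\head{Remark.} We do not decide whether the groups of type ${}^6D_4$ are rational without adding variables. We make no claim about groups with a non-split Allen algebra.

\section{Preliminaries}
We collect here the notation and the known results that we need. General references are (\cite{GPR}, \cite{KMRT}). In \S2 and \S3 the field $k$ is infinite. We write $k_s$ and $\kb$ for a separable and an algebraic closure of $k$. Base change to a $k$-algebra $R$ is indicated by a subscript.

\head{(a) Albert algebras, isotopes.} An Albert algebra $A$ has a unit $1$, a cubic norm $N$, an adjoint $x\mapsto x^{\#}$ with polarization $x\times y$, and a trace form $T(x,y)$. We put $T(x)=T(x,1)$ and $U_xy=T(x,y)x-x^{\#}\times y$. The derivative of $N$ at $x$ in the direction $y$ is $T(x^{\#},y)$.

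Let $\Oct$ be the split octonion algebra, with norm $n$ and trace $t$. We write the elements of the split Albert algebra $H_3(\Oct)$ as $x=\sum\alpha_ie_i+\sum u_i[jl]$, where $(ijl)$ runs over the cyclic permutations of $(123)$. Then
\begin{equation}\label{split}
\begin{aligned}
N(x)&=\alpha_1\alpha_2\alpha_3-\sum\alpha_in(u_i)+t(u_1u_2u_3),\\
x^{\#}&=\sum(\alpha_j\alpha_l-n(u_i))e_i+\sum(\overline{u_ju_l}-\alpha_iu_i)[jl].
\end{aligned}
\end{equation}

The structure group $\Str(A)$ is the group of similarities of $N$. It is connected and reductive, so its $k$-points are Zariski dense. Its elements preserve the relations $x^{\#}=0$ and $x\times y=0$, and those fixing $1$ are the automorphisms of $A$. For $x$ invertible, $U_x$ is a similarity with multiplier $N(x)^2$.

For $u\in A$ invertible, $A_u$ denotes the isotope of $A$ whose unit is $u$. Its norm is $N(u)^{-1}N$, and $\Str(A_u)=\Str(A)$.

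\head{(b) Cubic subalgebras, twisted compositions.} Let $L\subset A$ be a cubic \'etale subalgebra, not necessarily a field, and let $M$ be its orthogonal complement for $T$. Then $M$ is a free $L$-module of rank $8$ under $av:=-a\times v$. For $v\in M$ write
$$v^{\#}=-Q(v)+\beta(v),\qquad Q(v)\in L,\quad\beta(v)\in M.$$
The triple $(M,Q,\beta)$ is the \emph{twisted composition} of the pair $(A,L)$ (see \cite{KMRT}, \S38, and \cite{PR}). The map $Q$ is a nonsingular quadratic form over $L$, with polar form $Q(v,v')$. For $a\in L$ we have
\begin{equation}\label{springer}
\begin{gathered}
\beta(av)=a^{\#}\beta(v),\qquad Q(\beta(v))=Q(v)^{\#},\qquad Q(v,\beta(v))=N(v),\\
N(a+v)=N(a)-T(aQ(v))+N(v).
\end{gathered}
\end{equation}

Over $k_s$ we identify $A$ with $H_3(\Oct)$ and $L$ with the diagonal. Then $M=\Oct^3$, and for $v=(u_1,u_2,u_3)$ we have $Q(v)=\sum n(u_i)e_i$ and $\beta(v)=(\overline{u_2u_3},\overline{u_3u_1},\overline{u_1u_2})$. Note that
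\begin{equation}\label{peirce}
\Oct[jl]=\{x\mid e_j\times x=e_l\times x=0\}.
\end{equation}

For $u\in L^{\times}$ we embed $L$ in $A_u$ by $a\mapsto ua$. The $L$-module $M$ does not change, while $Q$ and $\beta$ are replaced by
\begin{equation}\label{isotope}
Q_u=N(u)^{-1}uQ,\qquad\beta_u=u^{-1}\beta.
\end{equation}

\head{(c) The groups $\bG$ and $\bH$.} Let $\bG=\Aut(A/L)$ be the pointwise stabilizer of $L$ in $\Str(A)$. It is a smooth, simply connected group of type $D_4$, and the Galois action on the outer nodes of its Dynkin diagram is given by $L$ (see \cite{KMRT}, \S38, and \cite{A}). The group $\bG(\kb)$ is transitive on the pairs $(u_1,u_2)$ with $n(u_1)=n(u_2)=1$ (see \cite{AG}). We write $\Gad$ for the adjoint group of $\bG$.

Let $\bH\subset\Str(A)$ be the subgroup of those $\phi$ that act on $L$ as multiplication by some $w\in L^{\times}$. Neither $\bG$ nor $\bH$ changes when $A$ is replaced by $A_u$ with $u\in L^{\times}$. By (\ref{peirce}), an element $\phi$ of $\bH$ preserves $M$ and is $L$-linear on it. Its multiplier is $N(w)$, where $w=\phi(1)$, and (\ref{springer}) gives
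\begin{equation}\label{mult}
Q(\phi(v))=w^{\#}Q(v).
\end{equation}

For $\lambda\in L^{\times}$, the similarity $z_{\lambda}=N(\lambda)U_{\lambda^{-1}}$ acts on $M$ as $\lambda$ and on $L$ as $N(\lambda)\lambda^{-2}$. These elements form a central torus $R_{L/k}\Gm$ of $\bH$, which meets $\bG$ in the centre of $\bG$. Hence there are exact sequences
\begin{equation}\label{exact}
1\to\bG\to\bH\xrightarrow{\ \phi\mapsto\phi(1)\ }R_{L/k}\Gm\to1,\qquad
1\to R_{L/k}\Gm\xrightarrow{\ z\ }\bH\to\Gad\to1.
\end{equation}

\head{(d) Three known theorems.} The following hold in every characteristic.

\smallskip\noindent
\emph{The Skolem-Noether theorem} (\cite{PST}, Thm. 3.1; \cite{P}, Thm. 5.2 and Remark 5.6). Every isomorphism between absolutely simple $9$-dimensional subalgebras of an Albert algebra $A$ extends to an automorphism of $A$.

We also use that, for such a subalgebra $S$, the automorphisms fixing $S$ pointwise form a simply connected group $\Aut(A/S)$ of type $A_2$, defined over the base field (see \cite{KMRT}, \S39.B).

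\smallskip\noindent
\emph{The cyclicity theorem} (\cite{Th2}). Every Albert division algebra has an isotope that contains a cyclic cubic field extension of the base field.

\smallskip\noindent
\emph{The Raghunathan-Ramanathan theorem} (\cite{RR}, see also \cite{G2}). Let $\mathbf{E}$ be a connected reductive group over a field $K$. An $\mathbf{E}$-torsor over $\Aff^1_K$ that becomes trivial over $\Aff^1_{K_s}$ is the pull-back of a torsor over $K$.

\head{(e) Rationality, $R$-triviality.} We write $X\approx Y$ if the integral $k$-varieties $X$ and $Y$ are birationally isomorphic over $k$. Thus $X$ is \emph{rational} if $X\approx\Aff^m$ for some $m$, and \emph{stably rational} if some $X\times\Aff^r$ is rational. A connected group is \emph{$R$-trivial} if, over every field extension $F$ of $k$, every $F$-point can be joined to the identity by a rational map from $\Aff^1_F$.

Semisimple groups of rank $2$ are rational, because their varieties of maximal tori and all $2$-dimensional tori are rational (see \cite{V}). Hilbert's Theorem 90, applied to the second sequence in (\ref{exact}), gives
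\begin{equation}\label{Had}
\bH\approx\Gad\times\Aff^3.
\end{equation}

We call a cubic \'etale algebra \emph{cyclic} if it is either a cyclic field extension or $k\times k\times k$. We can now state the main result.

\head{Theorem} (see Theorem \ref{main}). \emph{Let $L$ be a cubic \'etale subalgebra of an Albert algebra $A$, and let $\bG=\Aut(A/L)$. Then $\bG\times\Aff^{51}$ and $\Gad\times\Aff^{51}$ are rational. If $L$ is cyclic, then $\bG$ and $\Gad$ are rational.}

\vskip2mm
The consequences for trialitarian groups and for twisted compositions are Theorem \ref{trial}, Corollaries \ref{Rtriv} and \ref{WA}, and Theorem \ref{sphere}.

\section{Rationality results}
Throughout this section, $A$, $L$, $M$, $\bG$ and $\bH$ are as in \S2. We first attach a $9$-dimensional subalgebra to a general vector of $M$.

\head{Regular vectors.} Call $v\in M$ \emph{regular} if $Q(v)$ is invertible and
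$$N(v)^2-4N(Q(v))\neq0.$$
By (\ref{springer}), this expression is the discriminant of $Q$ on the pair $v,\beta(v)$. So these two vectors form a basis of a nonsingular $L$-submodule of $M$. The regular vectors form a nonempty open subset of $M$, stable under $L^{\times}$. For regular $v$ we put
$$S_v=L\oplus Lv\oplus L\beta(v),\qquad P(v)=kv\oplus k\,Q(v)\beta(v).$$
By (\ref{isotope}), regularity, $S_v$ and $P(v)$ do not change when we pass to $A_u$ with $u\in L^{\times}$.

Let $Z\subset M$ be the variety of vectors $v$ for which $Q(v)$ is a nonzero scalar. If $v$ is regular and $u=Q(v)^{-1}$, then $v$ lies in the variety $Z$ of $A_u$. Hence \emph{we may always assume that $Z$ has a regular $k$-point}, without changing $\bG$ or $\bH$.

\begin{lemma}\label{regular}
Let $v$ be regular. Then $S_v$ is an absolutely simple $9$-dimensional subalgebra of $A$. If $v\in Z$ and $\rho$ is an automorphism of $L$, then
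$$\rho_v(a+bv+c\beta(v))=\rho(a)+\rho(b)v+\rho(c)\beta(v)\qquad(a,b,c\in L)$$
defines an automorphism of $S_v$.
\end{lemma}
\begin{proof}
We may assume $k=\kb$. Multiplying $v$ by an element of $L^{\times}$, which is a scalar if $v\in Z$, we arrange that $Q(v)=1$. This changes neither $S_v$ nor $\rho_v$. By \S2 {\bf(c)} we may then assume $v=(1,1,\zeta)$ with $n(\zeta)=1$, so that $\beta(v)=(\overline{\zeta},\overline{\zeta},1)$. Regularity says that $k[\zeta]$ is a quadratic \'etale algebra. Hence $S_v=H_3(k[\zeta])\cong M_3(k)_+$.

For $x=bv+c\beta(v)$ put $\xi_i=b_i+c_i\overline{\zeta}$. Then $x=(\xi_1,\xi_2,\zeta\xi_3)$, and
$$N(a+x)=a_1a_2a_3-\sum a_in(\xi_i)+t(\zeta\xi_1\xi_2\xi_3).$$
Since $k[\zeta]$ is commutative, this is invariant under permutations of the indices. So $\rho_v$ preserves the norm and the unit of $S_v$, and is therefore an automorphism.
\end{proof}

The second assertion is a form of Thakur's extension lemma for the \'etale Tits process (\cite{Th1}, \S3).

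\begin{lemma}\label{Z}
The variety $Z$ is smooth and geometrically irreducible of dimension $22$. If it has a regular $k$-point, it is rational.
\end{lemma}
\begin{proof}
The map $Q:M\to L$ is smooth where $Q$ is invertible, so $Z$ is smooth of dimension $22$. Over $\kb$ it is the image of the product of $\Gm$ and three copies of the quadric $n=1$. Hence it is geometrically irreducible.

Let $v_0\in Z(k)$ be regular and put $P_0=P(v_0)=kv_0\oplus k\beta(v_0)$. By (\ref{springer}), $Q$ takes scalar values on $P_0$. Let $\Omega\subset M$ be the open set of those $v$ for which the linear map
$$P_0\to L/k,\qquad p\mapsto Q(v,p),$$
is bijective. It is stable under translation by $P_0$. It is nonempty, because $Q(v,v_0)$ and $Q(v,\beta(v_0))$ can be prescribed arbitrarily in $L$. For $p\in P_0$ we have
$$Q(v+p)\equiv Q(v)+Q(v,p)\pmod k.$$
So the variety $\{v\in\Omega\mid Q(v)\in k\}$ projects isomorphically onto the open subset $\Omega/P_0$ of the $22$-dimensional space $M/P_0$. It is not contained in the locus $Q=0$, which has dimension $21$. It therefore shares a dense open subset with $Z$.
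\end{proof}

\head{Cyclic subalgebras.} Assume now that $L$ is cyclic, and let $\rho$ be an automorphism of $L$ of order $3$. Let $\tG\subset\Str(A)$ be the subscheme of those $\phi$ for which there is $w\in L$ with $N(w)=1$ and
$$\phi(a)=w\rho(a)\quad\text{for all }a\in L.$$
Let $\Gamma\subset\tG$ be defined by $w=1$. Over $\kb$, a cyclic permutation of the indices in (\ref{split}) lies in $\Gamma$. So $\Gamma$ is a torsor under $\bG$, and $\tG$ is a torsor under the group $\bH_1$ of isometries in $\bH$. Both are smooth and geometrically irreducible, of dimensions $28$ and $30$.

An element $\phi$ of $\tG$ preserves $M$ and is $\rho$-semilinear on it. As in (\ref{mult}), we have
\begin{equation}\label{semi}
Q(\phi(v))=w^{-1}\rho(Q(v)).
\end{equation}

\begin{lemma}\label{fixv}
Let $F/k$ be a field extension and let $v\in M_F$ be regular. Let $\tG_v\subset\tG_F$ be the subscheme defined by $\phi(v)=v$. Then:
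\begin{enumerate}
\item[(i)] $\tG_v$ fixes $P(v)$ pointwise;
\item[(ii)] $\tG_v$ has an $F$-point, and its reduced subscheme is isomorphic to $\Aut(A_F/S_v)$;
\item[(iii)] $\tG_v\subset\Gamma_F$ if $v\in Z(F)$, and $\tG_v\cap\Gamma_F=\emptyset$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\phi(v)=v$, then (\ref{semi}) gives $w=\rho(Q(v))Q(v)^{-1}$. This proves (iii).

The scheme $\tG_F$ does not change when we pass to an isotope by an element of $L_F^{\times}$. So, for (i) and (ii), we may assume $v\in Z(F)$. Every point $\phi$ of $\tG_v$ is then an automorphism, and so fixes $\beta(v)$. This proves (i), and shows that $\tG_v$ is the scheme of automorphisms of $A_F$ extending $\rho_v$. By Lemma \ref{regular} and the Skolem-Noether theorem, it has an $F$-point. Translation by this point gives (ii).
\end{proof}

We write $M^{\phi}$ for the space of vectors in $M$ fixed by $\phi$.

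\begin{lemma}\label{open}
The elements $\phi$ for which $M^{\phi}$ has dimension $2$ and contains a regular vector form an open subset $\tG^{\circ}$ of $\tG$. This subset meets $\Gamma$.
\end{lemma}
\begin{proof}
We may assume $k=\kb$. Let $\phi\in\tG$ and write $w=u\rho(u)^{-1}$ with $u\in L^{\times}$. Then $L^{\phi}=ku$, and $\phi$ is an automorphism of $A_u$. A maximal torus of $\bG$ is maximal in $\Aut(A_u)$ and fixes $L$. Its conjugates are dense, so by semicontinuity every automorphism of $A_u$ fixes a subspace of dimension at least $3$. Hence $\dim M^{\phi}\geq2$ on all of $\tG$.

The locus where equality holds is therefore open, and over it the spaces $M^{\phi}$ form a vector bundle. Containing a regular vector is a further open condition.

Choose $g$ in a maximal torus of $\Aut(\Oct)$ such that $g$ and $g^3$ have the same fixed subalgebra $k\times k$. Let $\phi\in\Gamma$ be the product of $g$, acting on the entries, with the cyclic permutation inducing $\rho$. Then
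$$M^{\phi}=\{(\zeta,\zeta,\zeta)\mid\zeta\in k\times k\}.$$
For $\zeta=(s,s')$ with $ss'\neq0$ and $s^3\neq s'^3$, the vector $(\zeta,\zeta,\zeta)$ is regular.
\end{proof}

\begin{theorem}\label{cyclic}
If $L$ is cyclic, then $\bG$ and $\Gad$ are rational.
\end{theorem}
\begin{proof}
We assume that $Z$ has a regular $k$-point. By Lemma \ref{fixv}, $\Gamma$ then has a $k$-point, so $\Gamma\cong\bG$ and $\tG\cong\bH_1$ as varieties. Consider the morphism
$$\theta:\tG^{\circ}\to\mathrm{Gr}(2,M),\qquad\phi\mapsto M^{\phi},$$
to the Grassmannian of planes in the $k$-vector space $M$.

\head{Claim.} Let $P$ be a point of the image of $\theta$, not necessarily closed, with residue field $F$. Then $P=P(v)$ for every regular $v\in P$, and the reduced fibre of $\theta$ over $P$ is an $F$-rational variety of dimension $8$. If this fibre meets $\Gamma_F$, it is contained in $\Gamma_F$.

\vskip2mm
Indeed, $F$ is infinite, so $P\subset M_F$ contains a regular vector. Let $v$ be any such vector. By Lemma \ref{fixv}(i) we have $P=P(v)$, and the fibre is $\tG_v\cap\tG^{\circ}_F$. By (ii), its reduced subscheme is a nonempty open subset of a group of type $A_2$ over $F$, which is rational. The last assertion follows from (iii).

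\smallskip
We first treat $\bG$. Let $Y$ be the closure of $\theta(\Gamma\cap\tG^{\circ})$. The generic fibre of $\Gamma\cap\tG^{\circ}\to Y$ is integral, so the Claim gives $\Gamma\approx Y\times\Aff^8$. In particular $\dim Y=20$.

The tautological plane bundle over $Y$ maps to $M$ by $(P,v)\mapsto v$. This map is birational onto its image, with inverse $v\mapsto(P(v),v)$. The regular vectors in the image lie in $Z$, by Lemma \ref{fixv}(iii). Since $Z$ is integral of dimension $22$, we get $Y\times\Aff^2\approx Z$. Hence
$$\bG\approx Y\times\Aff^8\approx Z\times\Aff^6,$$
and this is rational by Lemma \ref{Z}.

\smallskip
We now treat $\Gad$. Let $\widetilde{Y}$ be the closure of the image of $\theta$. The same argument gives $\dim\widetilde{Y}=22$ and $\widetilde{Y}\times\Aff^2\approx M$.

Let $\bT=R_{L/k}\Gm/\Gm$, a rational torus of dimension $2$. It acts on $\tG$ by
$$\phi\mapsto z_{\lambda}\phi z_{\lambda}^{-1}=z_{\lambda/\rho(\lambda)}\,\phi.$$
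The map $\lambda\mapsto\lambda/\rho(\lambda)$ identifies $\bT$ with the norm one torus of $L$, and $z$ identifies the latter with the kernel of the surjection $\bH_1\to\Gad$. So $\tG$ is a $\bT$-torsor over $\Gad$. The open set $\tG^{\circ}$ is $\bT$-stable, and $\theta$ is equivariant for the action $P\mapsto\lambda P$ on planes.

Let $L_0\subset L$ be the kernel of the trace. The planes $\lambda L_0$ form an open subset of the variety of planes in $L$, on which $\bT$ acts simply transitively. Choose a regular $v\in M$ and an $L$-linear map $f:M\to L$ with $f(P(v))=L_0$. Then $P\mapsto f(P)$ is an equivariant morphism from a nonempty $\bT$-stable open subset of $\widetilde{Y}$ to $\bT$.

Let $Y_0$ be its fibre over $1$, and put $\Gamma_0=\theta^{-1}(Y_0)$. The action identifies $\bT\times Y_0$ and $\bT\times\Gamma_0$ with dense open subsets of $\widetilde{Y}$ and $\tG$. Thus $Y_0$ and $\Gamma_0$ are integral, $\Gamma_0\to Y_0$ is dominant, and $\Gamma_0\approx\Gad$. Applying the Claim to the generic point of $Y_0$, we obtain
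$$\Gad\approx Y_0\times\Aff^8\approx\widetilde{Y}\times\Aff^6\approx M\times\Aff^4.$$
So $\Gad$ is rational.
\end{proof}

\head{Torsors over affine spaces.} From now on $L$ is any cubic \'etale subalgebra. We compare $\bG$ with $\bH$, and then $\bH$ with $\Str(A)$. Both comparisons use the following consequence of the Raghunathan-Ramanathan theorem.

\begin{lemma}\label{constant}
Let $V$ be an affine space over $k$ and let $E$ be a $\bG$-torsor over an open subset $V^{\circ}\subset V$. Assume the following.
\begin{enumerate}
\item[(i)] $E$ has a $k$-point.
\item[(ii)] The generic fibre of $E$ becomes trivial over $k_s(V)$.
\item[(iii)] Let $D$ be a prime divisor of $V$ disjoint from $V^{\circ}$, and let $R$ be the henselization of the local ring of $V$ at $D$. Then the torsor induced by $E$ over the fraction field of $R$ extends to $R$.
\end{enumerate}
Then $E\to V^{\circ}$ has a rational section.
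\end{lemma}
\begin{proof}
Take as origin of $V$ the image of a $k$-point of $E$. Let $K=k(\mathbb{P}(V))$, and let $\Aff^1_K\to V$ be the generic line through the origin. Its function field is $k(V)$. Its local rings at the closed points other than $0$ are local rings of prime divisors of $V$. By (iii), and by gluing at finitely many closed points, the pull-back of $E$ extends to a torsor $E'$ over $\Aff^1_K$.

By (ii), $E'$ is generically trivial over $\Aff^1_{K_s}$. Since the variety of Borel subgroups is projective, $E'_{K_s}$ reduces to a Borel subgroup of the split group $\bG_{K_s}$. It is then trivial, because the coordinate ring of $\Aff^1_{K_s}$ is a principal ideal domain. By \S2 {\bf(d)}, $E'$ comes from $K$. Its fibre at $0$ is trivial, so $E'$ is trivial.
\end{proof}

The next proof uses a fibre product over the group of multipliers, a device of Merkurjev (see \cite{M}, \cite{CM}).

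\begin{proposition}\label{GH}
We have $\bG\times\Aff^{25}\approx\bH\times\Aff^{22}$.
\end{proposition}
\begin{proof}
Let $v_0\in Z(k)$ be regular and put $q=Q(v_0)\in k^{\times}$. Let $M^{\circ}\subset M$ be the open set where $Q$ is invertible. By (\ref{exact}),
$$E=\{(\phi,v)\in\bH\times M^{\circ}\mid\phi(1)=q^{-1}Q(v)\}$$
is a $\bG$-torsor over $M^{\circ}$. We check the conditions of Lemma \ref{constant}. The point $(\mathrm{id},v_0)$ gives (i).

\head{Claim.} Let $F/k$ be a field extension, $e\in L_F$ an idempotent with $eL_F=Fe$, and $v\in M^{\circ}(F)$. Define $c\in F^{\times}$ by $q^{-1}eQ(v)=ce$. Then $ce+(1-e)=\phi(1)$ for some $\phi\in\bH(F)$.

\vskip2mm
Put $x=e+ev$ and $x_0=e+ev_0$. Over $F_s$ we may write $e=e_1$ and $x=e_1+u[23]$. From (\ref{split}) we find that $x$ is invertible and
$$U_xe_1=e_1,\qquad U_xe_2=n(u)e_3,\qquad U_xe_3=n(u)e_2.$$
So $U_xU_{x_0}^{-1}$ acts on $L_F$ as multiplication by $e+c(1-e)$. The element $\phi=cU_{x_0}U_x^{-1}$ proves the Claim.

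\smallskip
Applying the Claim to $e_1,e_2,e_3$ over $k_s(M)$ and multiplying, we get (ii).

Now let $D$ and $R$ be as in (iii), let $F$ be the fraction field of $R$, and let $v\in M_R$ be the generic vector. Over $k_s$, the complement of $M^{\circ}$ is the union of the three distinct irreducible quadrics $n(u_i)=0$. A geometric generic point of $D$ lies on exactly one of them. Since $R$ is henselian, there is an idempotent $e\in L_R$ with $eL_R=Re$ such that $(1-e)Q(v)$ is a unit of $(1-e)L_R$. Hence
$$q^{-1}Q(v)=(ce+(1-e))\,w,\qquad w\in L_R^{\times}.$$
By the Claim, the fibres of $\bH\to R_{L/k}\Gm$ over $q^{-1}Q(v)$ and over $w$ are isomorphic as torsors over $F$. The second is defined over $R$. This gives (iii).

Thus $E\approx\bG\times M$. Multiplication by scalars identifies $E\times\Gm$ with the variety of pairs $(\phi,v)\in\bH\times M^{\circ}$ such that $\phi(1)$ is a scalar multiple of $Q(v)$. By (\ref{mult}), this condition says that $\phi(v)\in Z$. So $E\times\Gm\cong\bH\times Z$, and Lemma \ref{Z} finishes the proof.
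\end{proof}

\head{Frames.} Let $X$ be the cone of nonzero $x\in A$ with $x^{\#}=0$. By (\ref{split}), the points of $X_{k_s}$ with $\alpha_1=1$ are given by
\begin{equation}\label{cell}
\alpha_2=n(u_3),\qquad\alpha_3=n(u_2),\qquad u_1=\overline{u_2u_3},
\end{equation}
with $u_2$ and $u_3$ arbitrary. The cone $X$ is homogeneous under $\Str(A)$, so it is smooth of dimension $17$. Its $\kb$-points span $A_{\kb}$.

Over $k_s$, a linear map $\iota:L\to A$ is determined by the three elements $f_i=\iota(e_i)$. We call $\iota$ a \emph{frame} if all $f_i$ lie in $X$ and
$$\delta(\iota):=N(\iota(1))=T(f_1,f_2\times f_3)$$
is invertible. These conditions are Galois stable, so they define a smooth $k$-variety $\Fr$.

\begin{lemma}\label{frames}
The map $\Str(A)\to\Fr$, $\phi\mapsto\phi|_L$, is a $\bG$-torsor. It is surjective on $F$-points for every field $F\supset k_s$.
\end{lemma}
\begin{proof}
Let $\iota\in\Fr(F)$ and $u=\iota(1)$. We have $N(\sum s_if_i)=\delta(\iota)s_1s_2s_3$. So, in the isotope with unit $u$, the $f_i$ have adjoint $0$ and trace $1$, and their sum is the unit. They therefore form a complete system of orthogonal primitive idempotents.

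This isotope is split, since $A_F$ is split. By the coordinatization theorem (see \cite{GPR}), there is an isomorphism from $H_3(\Oct_F)$ onto it that takes $e_i$ to $f_i$. This proves the surjectivity. Hence the smooth variety $\Fr$ is homogeneous under $\Str(A)$, and the stabilizer of the inclusion $L\subset A$ is $\bG$.
\end{proof}

Let $V$ be the $k$-variety of linear maps $\iota$ with $f_i^{\#}=0$ and $T(f_i,e_i)=1$ for $i=1,2,3$. Send $\iota$ to the components of the $f_i$ in $\Oct[ij]\oplus\Oct[li]$. This map is Galois equivariant, so by (\ref{cell}) it identifies $V$ with a $k$-vector space of dimension $48$. The complement of $V\cap\Fr$ in $V$ is the hypersurface $\delta=0$.

\begin{lemma}\label{boundary}
Let $D$ be a component of the hypersurface $\delta=0$ in $V$. Let $\kappa=k(D)$, and let $\iota\in V(\kappa)$ be the generic point of $D$. Then $\delta$ vanishes to order one along $D$, and there is $y\in X(\kappa)$ with $y\times\iota(L)=0$.
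\end{lemma}
\begin{proof}
We first exclude two subsets of $V_{\kb}$ of codimension at least $2$.

An element $f\in X$ with $e_2\times f=0$ satisfies $\alpha_1=\alpha_3=0$, $u_2=0$ and $n(u_1)=n(u_3)=0$. Such elements form a cone of dimension at most $15$. By homogeneity of $X$, the condition $f_2\times f_3=0$ has codimension at least $2$ in $V_{\kb}$.

If $f_2\times f_3\neq0$, then $f_2,f_3$ can be completed to a frame, because $X$ spans $A$. By Lemma \ref{frames}, some similarity takes $(f_2,f_3)$ to $(e_2,e_3)$. In these coordinates, the condition $\alpha_1=0$, $u_2=u_3=0$ confines $f_1$ to a subspace of dimension $10$, namely $(f_2\times f_3)\times A$. So this condition also has codimension at least $2$.

Now work over $\overline{\kappa}$. After applying a similarity, we have $f_2=e_2$, $f_3=e_3$ and $f_1=\sum\alpha_ie_i+\sum u_i[jl]$, with $\alpha_1=0$ and $(u_2,u_3)\neq(0,0)$. By symmetry we assume $u_3\neq0$. From $f_1^{\#}=0$ we get $n(u_3)=0$ and $u_2u_3=0$.

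For $c\in\Oct$ and a scalar $s$, the elementary transformation
$$x\mapsto(1+scE_{12})\,x\,(1+s\overline{c}E_{21})$$
is an isometry of $N$. It takes $f_1$ to a point of $X$ whose first diagonal entry is $s\,n(c,u_3)+s^2n(c)\alpha_2$. Choose $c$ with $n(c,u_3)\neq0$. It follows that the differential of $\delta$ on $X^3$ is nonzero at $\iota$.

Near $\iota$, the variety $X^3$ is the product of $V$ with three copies of $\Gm$, acting by scaling. Since $\delta(\iota)=0$, the differential vanishes in the scaling directions. So it is nonzero on $V$, which proves the first assertion.

Let $W=\{y\in A_{\kappa}\mid y\times\iota(L)=0\}$, a $\kappa$-subspace of $A_{\kappa}$. By (\ref{peirce}) and (\ref{split}),
$$W_{\overline{\kappa}}=\{\eta[23]\mid u_3\eta=0,\ \ \eta u_2=0,\ \ n(\eta,u_1)=0\}.$$
The first equation forces $n(\eta)=0$, so the adjoint vanishes on $W$.

It remains to see that $W\neq0$. The first equation holds on the $4$-dimensional space $\overline{u}_3\Oct$. For $\eta=\overline{u}_3c$, the linearized alternative law gives
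$$\eta u_2=n(c,\overline{u}_2)\overline{u}_3-(\overline{u}_3\overline{u}_2)\overline{c}=n(c,\overline{u}_2)\overline{u}_3.$$
So the other two equations impose at most two linear conditions on $\overline{u}_3\Oct$. Thus $W\neq0$, and any nonzero $y\in W$ has the required properties.
\end{proof}

The next proposition is related to the weak Skolem-Noether theorem of Garibaldi and Petersson (\cite{GP}), which compares isomorphic cubic subalgebras of one Albert algebra. Here the unit is allowed to move as well.

\begin{proposition}\label{HStr}
We have $\bH\times\Aff^{48}\approx\Str(A)$.
\end{proposition}
\begin{proof}
Let $E$ be the restriction to $V\cap\Fr$ of the torsor in Lemma \ref{frames}. We check the conditions of Lemma \ref{constant}. The identity of $A$ gives (i), and Lemma \ref{frames} gives (ii).

Let $D$ and $R$ be as in (iii). Let $F$ and $\kappa$ be the fraction field and the residue field of $R$, and let $\iota\in V(R)$ be the generic point. It suffices to find $\phi\in\Str(A)(F)$ with $\phi\iota\in\Fr(R)$, since the fibres of the torsor over $\iota$ and over $\phi\iota$ are isomorphic.

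By Lemma \ref{boundary}, $\pi=\delta(\iota)$ is a uniformizer of $R$, and there is $y\in X(\kappa)$ with $y\times\iota(L)=0$ in $A_{\kappa}$. By density, there is $\psi\in\Str(A)(k)$ with $T(\psi y)\neq0$. We replace $\iota$ and $y$ by $\psi\iota$ and $\psi y$, and rescale $y$ so that $T(y)=1$. Then $\delta(\iota)$ is still a unit multiple of $\pi$.

Since $X$ is smooth and $R$ is henselian, $y$ lifts to an element $e\in A_R$ with $e^{\#}=0$ and $T(e)=1$. This is an idempotent. Let
$$A_R=A_2\oplus A_1\oplus A_0$$
be its Peirce decomposition, with summands of ranks $1$, $16$ and $10$. By (\ref{split}), the kernel of $x\mapsto y\times x$ on $A_{\kappa}$ is the reduction of $A_2\oplus A_1$. Hence
$$\iota(L)\subset A_2\oplus A_1\oplus\pi A_0.$$
The similarity $\phi=\pi^{-1}U_{\pi e+(1-e)}$ acts on $A_2,A_1,A_0$ by the scalars $\pi,1,\pi^{-1}$, and its multiplier is $\pi^{-1}$. Therefore $\phi\iota(L)\subset A_R$, and $\delta(\phi\iota)$ is a unit of $R$. So $\phi\iota\in\Fr(R)$, which proves (iii).

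We obtain a rational map $s:V\dashrightarrow\Str(A)$ with $s(\iota)|_L=\iota$. For general $\phi\in\Str(A)$, define $\iota_{\phi}\in V$ by
$$\iota_{\phi}(e_i)=T(\phi(e_i),e_i)^{-1}\phi(e_i).$$
The rational map $\phi\mapsto\iota_{\phi}$ is defined over $k$ and is dominant. The element $s(\iota_{\phi})^{-1}\phi$ multiplies each $e_i$ by a scalar, so it lies in $\bH$. Hence $(\iota,h)\mapsto s(\iota)h$ is a birational map $V\times\bH\dashrightarrow\Str(A)$, with inverse $\phi\mapsto(\iota_{\phi},s(\iota_{\phi})^{-1}\phi)$.
\end{proof}

\head{Main theorem.} The right hand side in Proposition \ref{HStr} depends neither on $L$ nor on the isotope. This lets us replace $L$ by a cyclic algebra.

\begin{theorem}\label{main}
Let $L$ be a cubic \'etale subalgebra of an Albert algebra $A$, and let $\bG=\Aut(A/L)$. Then $\bG\times\Aff^{51}$ and $\Gad\times\Aff^{51}$ are rational. If $L$ is cyclic, then $\bG$ and $\Gad$ are rational.
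\end{theorem}
\begin{proof}
The last assertion is Theorem \ref{cyclic}. In general, (\ref{Had}) and Propositions \ref{GH} and \ref{HStr} give
\begin{equation}\label{bridge}
\bG\times\Aff^{51}\approx\Gad\times\Aff^{51}\approx\bH\times\Aff^{48}\approx\Str(A).
\end{equation}

Some isotope $A'$ of $A$ contains a cyclic cubic \'etale subalgebra $L'$. Indeed, if $A$ is a division algebra this is the cyclicity theorem, and otherwise $A$ is reduced and contains $k\times k\times k$. We have $\Str(A')=\Str(A)$. Applying (\ref{bridge}) to the pair $(A',L')$, we find that all the varieties in (\ref{bridge}) are birational to $\Aut(A'/L')\times\Aff^{51}$. This variety is rational by Theorem \ref{cyclic}.
\end{proof}

\section{Rationality of ${}^3D_4$, stable rationality of ${}^6D_4$}
In this section $k$ is any field. To apply the Main theorem, we recall why every simply connected trialitarian group with trivial Tits algebras comes from an Albert algebra.

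Let $\bG$ be such a group and let $L/k$ be its cubic extension. Embed $L$ in $M_3(k)_+$, and hence in the split Albert algebra $A_{\mathrm{sp}}$. Put $\bG_0=\Aut(A_{\mathrm{sp}}/L)$. The group $\bG_0$ has trivial Tits algebras, since it acts on the $8$-dimensional $L$-vector space $L^{\perp}$.

Now $\bG$ is an inner form of $\bG_0$, and both groups have trivial Tits class. So the class in $H^1(k,\bG_0^{\mathrm{ad}})$ that defines $\bG$ lifts to $H^1(k,\bG_0)$ (see \cite{KMRT}, \S31). Twisting $A_{\mathrm{sp}}$ by a lift, we obtain an Albert algebra $A\supset L$ with $\bG\cong\Aut(A/L)$.

\begin{theorem}\label{trial}
Let $\bG$ be a simply connected or adjoint group of type ${}^3D_4$ or ${}^6D_4$ over a field $k$, with trivial Tits algebras. Then $\bG\times\Aff^{51}$ is rational. If $\bG$ has type ${}^3D_4$, then $\bG$ is rational.
\end{theorem}
\begin{proof}
For $k$ infinite, this follows from the discussion above and Theorem \ref{main}. For $k$ finite, $\bG$ is quasi-split. Its big cell is then the product of an affine space and a quasi-trivial torus, so $\bG$ is rational.
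\end{proof}

\begin{corollary}\label{Rtriv}
The groups in Theorem \ref{trial} are $R$-trivial.
\end{corollary}
\begin{proof}
The group $\bG\times\Gm^{51}$ is rational, hence $R$-trivial (see \cite{V}, Chap. 6). So is its direct factor $\bG$.
\end{proof}

\begin{corollary}\label{WA}
Let $\bG$ be as in Theorem \ref{trial}, and let $\mathcal{S}$ be a finite set of inequivalent nontrivial absolute values of $k$. Then $\bG(k)$ is dense in $\prod_{\nu\in\mathcal{S}}\bG(k_{\nu})$.
\end{corollary}
\begin{proof}
Some dense open subset $\Omega$ of $\bG\times\Aff^{51}$ is isomorphic to an open subset of an affine space. So $\Omega(k)$ is dense in $\prod\Omega(k_{\nu})$. By the implicit function theorem, $\Omega(k_{\nu})$ is dense in $(\bG\times\Aff^{51})(k_{\nu})$. It remains to project to $\bG$.
\end{proof}

\section{Stable rationality of twisted spheres}
We finish with an application to the equations of a twisted composition. Let $k$ be infinite, and let $A$, $L$ and $M$ be as in \S2. For a regular vector $v\in M$, consider the reduced variety
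$$\Sigma_v=\{x\in M\mid Q(x)=Q(v),\ N(x)=N(v)\}.$$
It is defined by three quadratic equations and one cubic equation in $24$ variables.

\begin{theorem}\label{sphere}
The variety $\Sigma_v$ is stably rational. If $L$ is cyclic, then $\Sigma_v\times\Aff^8$ is rational.
\end{theorem}
\begin{proof}
Let $F/k$ be a field extension and $x\in\Sigma_v(F)$. Then $x$ is regular. We claim that
$$a+bv+c\beta(v)\mapsto a+bx+c\beta(x)\qquad(a,b,c\in L_F)$$
is an isomorphism $(S_v)_F\to S_x$. This can be checked over $\overline{F}$. As in Lemma \ref{regular}, we may assume there that $v=(1,1,\zeta)$ and $x=(1,1,\zeta')$. The octonions $\zeta$ and $\zeta'$ have the same norm and the same trace. Our map is then induced by the isomorphism $\overline{F}[\zeta]\to\overline{F}[\zeta']$ taking $\zeta$ to $\zeta'$, which proves the claim.

By the Skolem-Noether theorem, $x=g(v)$ for some $g\in\bG(F)$. In particular $\Sigma_v$ is integral, and the orbit map $\bG\to\Sigma_v$ has a rational section. Its generic fibre is therefore isomorphic to a base change of the rational group $\Aut(A/S_v)$. So $\bG\approx\Sigma_v\times\Aff^8$, and the result follows from Theorem \ref{main}.
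\end{proof}

\end{document}
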